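\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\g}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}

\begin{document}
\title[Every operator attains its norm]{An infinite-dimensional Banach space on which every operator attains its norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an infinite-dimensional real Banach space $X$ such that every bounded linear operator from $X$ into $X$ attains its norm. This solves a problem of Ostrovskii. It also shows that the approximation hypothesis cannot be removed from the theorem of Holub and Mujica, according to which the existence of a non-compact operator between reflexive spaces implies the existence of an operator that does not attain its norm.
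\end{abstract}
\maketitle

{\bf 2020 Mathematics Subject Classification:} Primary 46B20, 47L05; Secondary 46B04, 46B28.

\section{\bf Introduction}

All Banach spaces are real. We write $B_X$ for the closed unit ball of $X$, $\mathcal L(X,Y)$ for the space of bounded linear operators, and $NA(X,Y)$ for the set of those $T\in\mathcal L(X,Y)$ such that $\|Tx\|=\|T\|$ for some $x\in B_X$.

Much of the theory of norm attaining operators asks how small the set $\mathcal L(X,Y)\setminus NA(X,Y)$ is. It has empty interior when $X$ is reflexive (Lindenstrauss \cite{Li}). It is meagre when $X$ has the Radon--Nikod\'ym property (Bourgain \cite{Bo}). It is $\sigma$-porous when $B_X$ is the closed convex hull of a symmetric set with the uniform separation property (Bachir \cite{Ba}). For $X=Y$, the question whether it can be empty was posed by Ostrovskii \cite[\S 12]{MP}; see also \cite[Problem 217]{GMZ} and \cite[Problem 1]{DJM}.

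\medskip
\noindent{\bf Problem.} {\it Is there an infinite-dimensional Banach space $X$ such that $NA(X,X)=\mathcal L(X,X)$?}
\medskip

Such a space must be reflexive by James' theorem, and separable by a result of Kalton \cite{Ka}. Holub \cite{Ho} proved that if $X$ and $Y$ are reflexive and one of them has the approximation property, then $NA(X,Y)=\mathcal L(X,Y)$ only when all operators from $X$ into $Y$ are compact. He suggested that the approximation hypothesis could be dropped, which would give a negative answer. The hypothesis was weakened by Mujica \cite{Mu} and by Dantas, Jung and Mart\'inez-Cervantes \cite{DJMC}. On the positive side, Dantas, Jung and Mart\'in \cite{DJM} recently proved that every operator on $c_0$ or on $\ell_1$ has a norm attaining {\it second adjoint}. They left open the problem above and its weaker version for first adjoints.

Our main result, Theorem \ref{main}, answers the problem affirmatively. The proof has an isomorphic part and an isometric part.

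In the first part we show that every operator on our space is a compact perturbation of a multiple of the identity. The first space with this property, which is not reflexive, is due to Argyros and Haydon \cite{AH}. From them and from Bourgain and Delbaen \cite{BD} we borrow the idea of imposing linear relations level by level. Here the relations are imposed on a reflexive tree space, similar in spirit to those of Odell and Schlumprecht \cite{OS}. We also use a coding of the kind introduced by Maurey and Rosenthal \cite{MR} and developed by Gowers and Maurey \cite{GM}.

No isomorphic property can settle the problem, since Ostrovskii showed that every infinite-dimensional space has an equivalent norm for which some operator does not attain its norm (see \cite[Section 5]{DJM}). Even a rank-one perturbation of the identity of a reflexive space may fail to attain its norm \cite{Sh}. In the second part we therefore work with the exact norm. We bound the duality pairing on the product of two unit balls by an explicit weakly upper semicontinuous function $\Phi$. We then show that the gap between the pairing and $\Phi$ can be closed by successive perturbations on which a given compact operator loses nothing. The last point rests on the trace estimates of Enflo \cite{En} and Davie \cite{Da}.

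Section \ref{S2} contains three finite lemmas and the definition of the space. In Section \ref{S3} we state and prove the main result. Section \ref{S4} gives some consequences.

\section{Notions and Definitions}\label{S2}

Throughout, $q=100$ and $p=100/99$. Positive integers used as positions are called {\it levels}. For intervals of levels, $I<J$ means $\max I<\min J$, and $I\pm1$ denotes the shifted interval. The symbol $\E$ denotes an average over a finite set.

\subsection{Three finite lemmas}

\begin{lemma}\label{slack}
There is a constant $C_0$ with the following property. Let $n\ge2$, $K\geq C_0\log n$ and $b\ge0$. For $k\le K$ let $b_k\ge b$, $\beta_k\ge0$ and $\mu_k\in[0,2n]$, with $b_{k-1}\ge b_k+\beta_k$ when $k\ge2$. Then for some $k$,
\[
\Theta_k:=\big((\beta_k+b_k)(\mu_k+1)\big)^{1/q}-(\beta_k\mu_k)^{1/q}\ge \tfrac12 b^{1/q}.
\]
\end{lemma}
\begin{proof}
Suppose not, so that $b>0$. Since $\Theta_k\ge b_k^{1/q}-\beta_k^{1/q}$, we have $\beta_k>2^{-q}b_k$ for all $k$. Hence $b_1\ge(1+2^{-q})^{K-1}b$. On the other hand,
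\[
\Theta_1\ge b_1^{1/q}\big((\mu_1+1)^{1/q}-\mu_1^{1/q}\big)\ge b_1^{1/q}/(3qn).
\]
Thus $(1+2^{-q})^{K-1}\le(3qn)^q$, which is false if $C_0$ is large.
\end{proof}

The next lemma continues a decomposition of a real path $u$ into $K$ paths by one step.

\begin{lemma}\label{split}
Let $a<n$. Let $u(i)$ $(a\le i\le n)$ and $u_k(i)$ $(a\le i<n,\ k\le K)$ be real numbers, with $u_k(a)=0$ and $\sum_ku_k(i)=u(i)$ for $i<n$. Let $\rho_i\ge|u(n)-u(i)|$ for $a\le i<n$, and let $O_1,\dots,O_K$ be closed intervals of $\R$, at least one of which contains $u(n)$. Suppose that
\begin{equation}\label{constr}
u_k(l)\in O_k,\qquad |u_k(l)-u_k(i)|\le\rho_i\quad(a\le i<l)
\end{equation}
for all $k$ and all $a\le l<n$. Then there are numbers $u_k(n)$ with sum $u(n)$ such that \eqref{constr} holds for $l=n$ and
\[
\sum_k|u_k(n)-u_k(n-1)|=|u(n)-u(n-1)|.
\]
\end{lemma}
\begin{proof}
By symmetry assume that $u(n)\ge u(n-1)$. Let $U_k$ be the least of the numbers $\sup O_k$ and $u_k(i)+\rho_i$. Then $U_k\ge u_k(n-1)$, and every point of $[u_k(n-1),U_k]$ satisfies the constraints. So it suffices to show that $\sum_kU_k\ge u(n)$.

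If $U_k=\sup O_k$ for all $k$, then all the $U_k$ are nonnegative and one of them is at least $u(n)$. Otherwise let $i$ be the largest index such that $U_k=u_k(i)+\rho_i$ for some $k$. By \eqref{constr}, $U_{k'}\ge u_{k'}(i)$ for every $k'$. Hence the sum is at least $u(i)+\rho_i\ge u(n)$.
\end{proof}

The third lemma is a variant of Davie's construction \cite{Da}. Fix a large integer $k_0$. For $k\ge2$ take disjoint sets $D_k$ with $|D_k|=2^{k+k_0}$, and let $\Omega_k=\{-1,1\}^{5(k+k_0)}$ carry the uniform probability. Put $D_1=\emptyset$.

\begin{lemma}\label{davie}
For $k\geq 2$ and $d\in D_k$ there are $\pm1$-valued functions $z_d$ on $\Omega_k$ and $z_d'$ on $\Omega_{k+1}$ with the following properties. Let $e_d$ be the function equal to $z_d$ on $\Omega_k$, to $z'_d$ on $\Omega_{k+1}$, and to $0$ on the other sets $\Omega_l$.

$(a)$ $|\E_{d\in D_k}e_d(\omega)e_d(\omega')|\le|D_k|^{-1/3}$ whenever $\omega\ne\omega'$.

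$(b)$ The functions $z_d$ $(d\in D_k)$ and $z'_d$ $(d\in D_{k-1})$ form an orthonormal system on $\Omega_k$. Every family $c$ of real numbers indexed by this system is the family of coefficients of a function $\varphi$ on $\Omega_k$ with $\|\varphi\|_\infty\le2\|c\|_2$.
\end{lemma}
\begin{proof}
Choose all these functions independently and uniformly among the characters and their negatives. For distinct $\omega,\omega'\in\Omega_k\cup\Omega_{k+1}$, the numbers $e_d(\omega)e_d(\omega')$, $d\in D_k$, are independent symmetric signs. By Hoeffding's inequality, $(a)$ fails for a given $k$ with probability at most $2(33|D_k|^5)^2\exp(-|D_k|^{1/3}/2)$. The probability that some product of two or four members of the system in $(b)$, with distinct indices, is constant is at most $16/|D_k|$. For $k_0$ large, the sum of all these probabilities is less than $1$.

Outside these events the system is orthonormal, and its linear combinations satisfy $\|\psi\|_4^4\le3\|\psi\|_2^4$. Therefore $\|\psi\|_2\le\sqrt3\|\psi\|_1$, and the Hahn--Banach theorem gives $(b)$.
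\end{proof}

\subsection{The space}
Choose integers $m_j$, put $n_j=m_j^{4^j}$, and let $K_j$ be the least even integer greater than $1+C_0\log n_j$. We take $(m_j)$ increasing so fast that
\begin{equation}\label{growth}
m_1\ge10^6,\qquad m_j\ge400\,jK_jn_{j-1}\quad(j\ge2).
\end{equation}
Let $H_n=L_p(\Omega_{2n})\oplus_pL_p(\Omega_{2n+1})$.

By induction on $n$ we shall define finitely many {\it nodes} of level $n$, a finite-dimensional space $E_n\supset H_n$, a norm on $Z_n=E_1\oplus\dots\oplus E_n$, a finite set $F_n\subset E_n$, and a vector $x_{n+1}\in Z_n$ with $\|x_{n+1}\|<1$. We start with $x_1=0$.

Let $P_I$ be the projection onto the levels in $I$, and put $P_i=P_{[1,i]}$, $P_0=0$ and $Q_i=\Id-P_i$. We use the same letters for the adjoints. For a vector or a functional $x$, $\ran x$ is the smallest interval of levels supporting it, and
\[
A_i(x):=1-\|P_ix\|^q .
\]
Vectors are {\it successive} if their ranges are.

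\begin{definition}
A {\it string} on $[a,b]$ is a sequence $y=(y_l,c_l)_{a\le l\le b}$, where $y_l\in F_l$ and $c_l$ is a positive integer multiple of $2^{-l-1}$, such that
\[
\Big\|\sum_{l\in I}y_l\Big\|^q\le\sum_{l\in I}c_l\le1\quad\text{for every interval }I\subset[a,b].
\]
It is {\it full} if $\sum_l c_l=1$. We also write $y$ for the vector $\sum_l y_l$.
\end{definition}

\noindent{\bf Nodes.} Every node has a level, a {\it weight}, a {\it root} and a {\it branch}. The branch is a finite sequence of nodes of increasing levels, divided into {\it blocks}. The {\it age} of a node is the number of these blocks. Its {\it span} is the interval from the level of its root to its own level.

A {\it junction} of weight $j$ is a tuple $\g=(h_1,\dots,h_{K_j})$ of nodes of weight $j$ and age less than $n_j$, with successive spans. There are two kinds of nodes of level $n$.

$(1)$ For each $j\le n$ there is a node of weight $j$ which is its own root and has empty branch.

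$(2)$ The other nodes are the triples $t=(\g,y,k)$. Here $\g=(h_1,\dots,h_{K_j})$ is a junction of some weight $j$, $k\le K_j$, and $y$ is a string on some $[a,n-1]$ which is admissible for $j$ in the sense below, with $a$ at least the level of $h_{K_j}$. This node has weight $j$, {\it colour} $h_k$, {\it cost} $c(t)=c_{n-1}$, and the same root as $h_k$. The nodes $(\g,y',k)$, where $y'$ runs over the nonempty initial parts of $y$, form the block $\zeta(\g,y,k)$. This block occupies the levels $[a+1,n]$. The branch of $t$ is the branch of $h_k$ followed by this block.

To define admissibility, split the even positive integers into infinitely many infinite sets. Assign these sets, in order, to the nodes of odd weight as they are created, and call $L_h$ the set assigned to $h$. Every string is {\it admissible} for an odd weight. A string is {\it admissible} for an even weight $j$ if all its entries $y_l$ are linear combinations of the vectors $\delta_t$ defined below, with $t$ of a colour $h$ such that $j\in L_h$.

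A {\it segment} is a nonempty set $\sigma$ of consecutive nodes of a branch. Its cost is
\[
\mu(\sigma)=\sum_{t\in\sigma}c(t)+(\text{number of blocks met by }\sigma)-1 .
\]
It is at most $2n_j$ if $\sigma$ has weight $j$.

\medskip
\noindent{\bf The norm.} Let $E_n$ be the direct sum of $H_n$ and of a space with basis $(\delta_t)$, indexed by the triples $t$ of level $n$. We identify a segment $\sigma$ with the vector $\sum_{t\in\sigma}\delta_t$. Put $a_n=(1-\|x_n\|^q)^{1/q}$. The {\it tests} of level $n$ are:
\begin{itemize}
\item[(V1)] the nonzero vectors of $B_{H_n}$;
\item[(V2)] $\mu(\sigma)^{-1/q}\sigma$, for the segments $\sigma$ ending at level $n$;
\item[(V3)] $4c_{n-1}^{-1/q}\sum_k\delta_{(\g,y,k)}$, for $\g$ and $y$ as in $(2)$;
\item[(V4)] $A_i(x_n)^{-1/q}(Q_ix_n+a_nz_d)$, for $0\le i<n$ and $d\in D_{2n}$.
\end{itemize}
For a finite interval $I$, let $C_I$ be the convex hull of the vectors $\sum_s\lambda_sv_s$, where the $v_s$ are successive tests with ranges in $I$ and $\sum_s|\lambda_s|^p\le1$. The unit ball of $Z_n$ is $C_{[1,n]}$.

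Let $F_n$ be a finite $2^{-n-3}$-net of $B_{E_n}$ containing $0$ and all the $\delta_t$ of level $n$. By the usual bookkeeping, choose the vectors $x_n$ so that every point of the open unit ball of every $Z_m$ is a cluster point of $(x_n)$.

\begin{lemma}\label{fdd}
The norms of the spaces $Z_n$ agree, and the completion $Z$ of their union is reflexive. For $z\in Z$, $G\in Z^*$, every interval $I$ and every $l$,
\begin{gather}
\|P_IG\|^q=\sup\Big\{\sum_s|G(v_s)|^q:\ v_s\text{ successive tests with ranges in }I\Big\},\label{dual}\\
\|P_lz\|^q+\|Q_lz\|^q\le\|z\|^q,\qquad \|P_lG\|^q+\|Q_lG\|^q\le\|G\|^q.\label{lower}
\end{gather}
\end{lemma}
\begin{proof}
We show by induction on $n$ that $P_IB_{Z_n}=C_I$ for $I\subset[1,n]$, and that the first inequality of \eqref{lower} holds in $Z_n$.

Let $v$ be a test of level $n$. Then $P_Iv$ is a multiple of a test by a scalar in $[0,1]$, unless $v$ is of type (V4) and $n\notin I$. In that case $P_Iv\in B_{Z_{n-1}}$, because $\|Q_ix_n\|^q\le A_i(x_n)$. So in all cases $P_Iv\in C_{I\cap\ran v}$, where $C_\emptyset=\{0\}$. This gives $P_IB_{Z_n}=C_I$. It follows that the norms agree and that successive vectors satisfy an upper $\ell_p$ estimate with constant $1$.

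Next, every test satisfies $\|P_lv\|^q+\|Q_lv\|^q\le1$. For (V2) this follows from the superadditivity of $\mu$. For (V4) and $i<l<n$ it follows from
\[
\|P_{(i,l]}x_n\|^q\le A_i(x_n)-A_l(x_n),\qquad\|Q_lx_n+a_nz_d\|^q\le A_l(x_n).
\]
Let $z=\sum_s\lambda_sv_s$ be as in the definition of $C_{[1,n]}$. At most one $v_s$ is cut at $l$. So, for some $s$ and some $\alpha,\alpha'\ge0$ with $\alpha+|\lambda_s|^p+\alpha'\le1$,
\[
\|P_lz\|^p\le\alpha+|\lambda_s|^p\|P_lv_s\|^p,\qquad \|Q_lz\|^p\le|\lambda_s|^p\|Q_lv_s\|^p+\alpha'.
\]
The triangle inequality in $\ell_{q/p}^2$ gives $\|P_lz\|^q+\|Q_lz\|^q\le1$, and convexity completes the induction.

The decomposition $(E_n)$ is thus shrinking and boundedly complete, so $Z$ is reflexive. Formula \eqref{dual} follows by duality, and it implies the second inequality of \eqref{lower}.
\end{proof}

Let $\nu$ be a finite measure on the levels. We say that $G$ is {\it $\nu$-controlled} if $\|P_IG\|^q\le\nu(I)$ for all intervals $I$. By \eqref{dual}, this means that $|G(v)|^q\le\nu(\ran v)$ for all tests $v$. By \eqref{lower}, every $G\in Z^*$ is controlled by the measure
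\[
\nu_G(\{l\})=\|P_lG\|^q-\|P_{l-1}G\|^q,
\]
whose mass is $\|G\|^q$. Let $H$ be the closed span of the spaces $H_n$. We write $\Pi_jG$ for the restriction of $G$ to the nodes of weight $j$, extended by zero.

\begin{remark}\label{rem}
$(a)$ If $G$ vanishes on $H_n$, the tests (V4) of level $n$ may be omitted in \eqref{dual} and in checking control. Indeed, for such a test $G(v)=G(P_{n-1}v)$, and $\|P_{n-1}v\|\le1$. So only (V2) and (V3) matter for functionals vanishing on $H$. Consequently $\|\sum_j\pm\Pi_jG\|\le\|G\|$ for all $G\in Z^*$, and the $H$-part $G-\sum_j\Pi_jG$ has norm at most $2\|G\|$.

$(b)$ A vector of norm at most $1/4$ with range in $[a,b]$ is within $2^{-a}$ of a full string on $[a,b]$. To see this, approximate its coordinates in the sets $F_l$, round the increments of $\|P_ly\|^q$ upwards to obtain the $c_l$, and then increase $c_b$.
\end{remark}

\begin{definition}
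The space $X$ is the quotient of $Z$ by the closed span of the vectors
\[
z_d-z_d'\qquad\text{and}\qquad\sum_k\delta_{(\g,y,k)}-y_{n-1}/m_j,
\]
for all $d$ and all $\g,y,j,n$ as in $(2)$.
\end{definition}

The space $X$ is separable and reflexive. We regard $X^*$ as a subspace of $Z^*$, and we omit the quotient map when we apply an operator on $X$ to a vector of $Z$. In $X$ we have
\begin{equation}\label{rel}
\sum_{k\le K_j}\zeta(\g,y,k)=y/m_j .
\end{equation}
A functional $G\in Z^*$ is {\it compatible} if $G(z_d)=G(z_d')$ for all $d$. It is {\it balanced} if it vanishes on all the tests (V3).

\section{Main result}\label{S3}

\begin{theorem}\label{main}
The Banach space $X$ is infinite-dimensional, and every bounded linear operator from $X$ into $X$ attains its norm.
\end{theorem}

The proof is completed at the end of this section. Lemmas \ref{ext} and \ref{chain} provide functionals and vectors. Propositions \ref{colour}, \ref{modH} and \ref{intoH} describe the operators on $X$. Lemma \ref{trace} and Proposition \ref{step} contain the isometric argument.

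\subsection{Functionals and vectors}

\begin{lemma}\label{ext}
Let $\Gamma$ be a set of nodes with a common root, possibly empty, and let $s\in Z^*$. In each of the following cases there is $r\in Z^*$ which vanishes on $H$ and on the nodes with colour in $\Gamma$, and which has the stated properties.

$(a)$ If $s$ is compatible and balanced, then $s+r\in X^*$, $\|r\|\le10^{-4}\|s\|$ and $\|\Pi_jr\|\le100\|s\|/m_j$. Moreover, for every block $\zeta=\zeta(\g,y,k)$ of weight $j$ and every interval $I$,
\begin{equation}\label{osc}
|r(P_I\zeta)|\le m_j^{-1}\max\{|(s+r)(P_{I'}y)|:\ I'\subset I-1\text{ an interval}\}.
\end{equation}

$(b)$ If $s$ is supported by the nodes with colour in $\Gamma$, then $s+r\in X^*$ and $\|r\|\le6\|s\|$.

$(c)$ If $s\in X^*$, then $s-r$ is balanced and $\|r\|\le10^{-4}\|s\|$.
\end{lemma}
\begin{proof}
Write $G=s+r$ in cases $(a)$ and $(b)$, and $G=s$ in case $(c)$. Put $\theta=1$ in case $(b)$ and $\theta=0$ otherwise, and let $\eps_j=\theta+20/m_j$. Define $\nu(\{l\})=\sum_{i\le l}2^{i-l}\nu_s(\{i\})$. Then $\nu\ge\nu_s$, the mass of $\nu$ is $2\|s\|^q$, and $\nu(I-1)\le2\nu(I)$. We construct $r$ level by level so that, for tests $v$ of weight $j$,
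\begin{equation}\label{inv}
|r(v)|\le2\eps_j\nu(\ran v)^{1/q}\ \text{ on (V2)},\qquad |r(v)|\le4\eps_j\nu(\ran v)^{1/q}\ \text{ on (V3)}.
\end{equation}

Suppose this is done below level $n$. By Remark \ref{rem}, $\|P_IG\|\le10\nu(I)^{1/q}$ for $I\subset[1,n)$. Fix $\g=(h_k)$ of weight $j$ and $y$ on $[a,n-1]$ as in $(2)$, and write $\zeta_k=\zeta(\g,y,k)$. Put
\[
u(i)=G(P_{i-1}y)/m_j-\theta\sum_ks(P_i\zeta_k),\qquad u_k(i)=r(P_i\zeta_k).
\]
We have to arrange that $\sum_ku_k(n)=u(n)$; the same identity for $i<n$ was arranged at the earlier levels. At most one $h_k$ belongs to $\Gamma$, since the spans are disjoint. For that $k$ we keep $u_k=0$, and we discard it. Let
\[
\rho_i=\max_{i\le i'\le l\le n}|u(l)-u(i')|\le\eps_j\big(\nu(i,n]\,(c_i+\dots+c_{n-1})\big)^{1/q}.
\]
Let $O_k$ be the interval of those values of $u_k(n)$ for which \eqref{inv} holds on all the segments that contain $h_k$ and end at $(\g,y,k)$. These bounds and the numbers $\rho_i$ increase with $n$, so \eqref{constr} holds for $l<n$ by induction.

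We claim that some $O_k$ contains $u(n)$. Otherwise choose, for each $k$, a segment whose bound is violated by this value. Consider its part in the branch of $h_k$. Let $\mu_k$ be the cost of this part and $\beta_k$ the $\nu$-measure of its range. Put $b_k=\nu(\text{level of }h_k,n]$ and $b=\nu(a,n]$. Since the spans are successive, Lemma \ref{slack} applies to these numbers. But the violations give
\[
2\eps_j\Theta_k<|u(n)|\le\eps_jb^{1/q}\quad\text{for all }k,
\]
a contradiction.

Lemma \ref{split} now defines $r$ on the nodes $(\g,y,k)$. The bound on $\rho_i$ gives \eqref{inv} for the segments contained in $\zeta_k$ and for (V3). In case $(a)$, the definition of $\rho_i$ gives \eqref{osc}. Finally, \eqref{inv} implies $\|\Pi_jr\|\le5\eps_j\|s\|$ and $\|r\|\le5\eps_1\|s\|$.
\end{proof}

By \eqref{osc}, the range of $s+r$ in $(a)$ does not begin before that of $s$. By $(a)$ and Remark \ref{rem}, every compatible functional on $H$ extends to an element of $X^*$ with at most three times its norm. Hence the image $X_H$ of $H$ in $X$ is closed. It is infinite-dimensional, since the functionals $e_d$ are compatible and linearly independent.

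\begin{lemma}\label{chain}
For every $j$ there is $M$ with the following property. Let $y^1,\dots,y^M$ be strings admissible for $j$, on intervals $J_1<\dots<J_M$, and let $\varphi_i\in X^*$ satisfy $\varphi_i(y^i)\ge\eps$. Assume that
\begin{itemize}
\item[$(*)$] the intervals $[1,j],J_1,\dots,J_M$ are separated by gaps of more than $K_j+1$ levels, and $\|P_{J_{i'}+1}\varphi_i\|\le n_j^{-2}$ for $i'\ne i$.
\end{itemize}
Then there are a set $A\subset[1,M]$ with $|A|=n_j$ and a vector $v\in Z$, supported after $\min J_1$, such that
\[
\|v\|\le2n_j^{1/q},\qquad\sum_{i\in A}\varphi_i(v)\ge\frac{\eps n_j}{m_jK_j}-1.
\]
\end{lemma}
\begin{proof}
Let $M_1=1$ and $M_{r+1}=K_jM_r+1$. We claim that for $r\le n_j$, any $M_r$ consecutive strings give a node of weight $j$ and age $r$ whose blocks have the form $\zeta(\g,y^i,k)$, with $\varphi_i(\zeta(\g,y^i,k))\ge\eps/(m_jK_j)$. The span of this node starts at most $K_j$ levels before these strings and ends one level after them.

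For $r=1$, form a junction from $K_j$ roots just before the string. For $r+1$, form it from the nodes given by the first $K_j$ groups of $M_r$ strings. In both cases \eqref{rel}, applied to the last string, gives a suitable $k$. Take $M=M_{n_j}$, and let $v$ be the branch of the final node.
\end{proof}

We shall use this lemma with $\varphi_i=T^*g_i$, for families built one member at a time. The new functional $g_i$ will have bounded norm, and $g_i$ and $y^i$ will be supported as far out as we wish. Condition $(*)$ can then always be ensured. Indeed, $\|P_{J+1}T^*g\|$ tends to $0$ when $g$ is fixed and $\min J\to\infty$, and also when $J$ is fixed, $g$ is bounded and $\min\ran g\to\infty$.

We shall also use the fact that a weakly null sequence in a quotient of a reflexive space has a subsequence with weakly null lifts. One takes almost optimal lifts and subtracts a weak limit, which at most doubles the bound on their norms.

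\subsection{The operators on $X$}
Fix $T\in\mathcal L(X,X)$. For a node $h$ of odd weight, let $Y_h\subset X$ be the closed span of $X_H$ and of the vectors $\delta_t$ with $t$ of colour $h$.

\begin{proposition}\label{colour}
If $(y^i)$ is a sequence of blocks of colour $h$ with $\min\ran y^i\to\infty$, then $\dist(Ty^i,Y_h)\to0$.
\end{proposition}
\begin{proof}
Suppose, after passing to a subsequence, that the distances tend to $\eps>0$. Each $y^i$, with the entries $(\delta_t,c(t))$, is a string admissible for all $j\in L_h$.

\smallskip
{\it Step 1: balanced functionals.} We may assume that the classes of $Ty^i$ in $X/Y_h$ have weakly null lifts $z^i\in Z$ with $\|z^i\|\le3\eps$. Take a norming functional of each class, apply Lemma \ref{ext}$(c)$ with $\Gamma=\{h\}$, and restrict the result to a finite interval $W_i$ which almost supports $z^i$, with $\min W_i\to\infty$. For large $i$ we obtain balanced functionals $s_i$ with range in $W_i$, vanishing on $H$ and on the colour $h$, such that $\|s_i\|\le2$ and $s_i(z^i)\ge0.9\eps$.

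By Remark \ref{rem}, $\sum_l|(\Pi_ls_i)(z^i)|\le6\eps$. We may assume that each term converges as $i\to\infty$, and then the limits are summable. So every large $j\in L_h$ has the following property: for every $j'$ and all large $i$, deleting from $s_i$ the weights in $[j,j']$ changes $s_i(z^i)$ by at most $0.1\eps$. Fix such a $j$ and put $\eta=n_j^{-q}$.

Let $R<W_i$ be an interval and let $t$ be a triple with level in $W_i$. Consider the nodes of its block up to and including $t$. Let $\gamma,\gamma',\gamma''$ be the total costs of those which lie in $R$, between $R$ and $W_i$, and in $W_i$, respectively. Define
\[
U_i(R)=\{t:\ \eta\gamma'<\gamma''<\gamma/\eta\}.
\]
Only one block of a given branch can meet both $W_i$ and an earlier level. Along this block $\gamma$ and $\gamma'$ are constant and $\gamma''$ increases. So $U_i(R)$ meets each branch in a segment of a single block, if at all. Also, whether $(\g,y,k)$ belongs to $U_i(R)$ does not depend on $k$. Hence, if $s$ is balanced, then $1_{U_i(R)}s$ is balanced and has norm at most $\|s\|$.

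Let $R_1<\dots<R_N<W_i$. If $t$ lies in $m$ of the sets $U_i(R_k)$, then for the first of them $(m-1)\eta\gamma''\le\gamma'<\gamma''/\eta$. Thus $m\le1+\eta^{-2}$. H\"older's inequality on each segment gives, for balanced $s$,
\[
\Big\|\sum_k\pm1_{U_i(R_k)}s\Big\|\le N^{1/p}(1+\eta^{-2})^{1/q}\|s\|.
\]
So there is $N$, depending only on $j$, such that if $\|s\|\le2$, then $|(1_{U_i(R_k)}s)(z^i)|\le0.1\eps$ for some $k$.

\smallskip
{\it Step 2: a finite family.} For every $M$, and beyond any given level, we can find $M$ indices, which we rename $1,\dots,M$, and the following objects: balanced functionals $s_i'$ with ranges in $W_i$; their extensions $g_i=s_i'+r_i$ given by Lemma \ref{ext}$(a)$ with $\Gamma=\{h\}$; and successive intervals $W_i^+\supset W_i$ with $\min W_i^+=\min W_i$. They satisfy $(*)$ for $\varphi_i=T^*g_i$, and:
\begin{itemize}
\item[(i)] $\|s_i'\|\le4$, $g_i$ vanishes on $Y_h$, $g_i(Ty^i)\ge\eps/2$, and $\|g_i-P_{W_i^+}g_i\|\le1/n_j$;
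\item[(ii)] no weight $l\ge j$ occurs in two of the $s_i'$;
\item[(iii)] for $i>1$, $s_i'$ vanishes on $U_i(R)$ for some interval $R<W_i$ containing $W_1^+,\dots,W_{i-1}^+$.
\end{itemize}
For $M=1$ take $s_i'=s_i$. To pass from $M$ to $M+1$, take $N$ families of size $M$ lying in successive intervals $R_1,\dots,R_N$, and take $i$ very large. Delete from $s_i$ the weights in $[j,\max R_N]$, and then delete a set $U_i(R_k)$ chosen as in Step 1. The resulting $s_i'$ satisfies $s_i'(z^i)\ge0.7\eps$. Therefore $g_i(Ty^i)=g_i(z^i)\ge\eps/2$. Choose $W_i^+$ long enough and append $i$ to the $k$-th family.

We fix such a family with $M$ as in Lemma \ref{chain}. Below, $A$ denotes a subset of $[1,M]$ with $|A|\le n_j$, and $I_i$ denotes an arbitrary subinterval of $W_i^+$.

\smallskip
{\it Step 3: a segment inside a block.} If $\sigma$ is contained in one block and has cost $\mu$, then
\begin{equation}\label{inner}
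\sum_{i\in A}|s_i'(P_{I_i}\sigma)|\le8\mu^{1/q}.
\end{equation}
Indeed, let $i_1$ be the first $i\in A$ such that $W_i$ meets $\ran\sigma$. For $i>i_1$, a node of $\sigma$ in $W_i$ has $\gamma',\gamma''\le\mu$, with $R$ as in (iii). If $s_i'$ does not vanish at this node, then either $\gamma''\le\eta\gamma'\le\eta\mu$, or $\gamma\le\eta\gamma''\le\eta\mu$. Let $i^*$ be the last $i>i_1$ in $A$ for which the second case occurs, or $i_1$ if there is none.

For $i<i^*$, the part of $\sigma$ in $W_i$ has cost at most $\eta\mu$. For $i>i^*$, the functional $s_i'$ vanishes on this part outside an initial segment of cost at most $\eta\mu$. So the sum is at most $4\mu^{1/q}+4n_j(\eta\mu)^{1/q}$, which is \eqref{inner}.

\smallskip
{\it Step 4: an upper estimate.} Put $\kappa=1/p-2\cdot4^{-j}$, and let $\Lambda<\infty$ be the least constant such that
\[
\sum_{i\in A}|g_i(P_{I_i}z)|\le\Lambda|A|^\kappa\|z\|
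\]
for all $A$, $(I_i)$ and $z\in Z$. We show that $\Lambda\le30n_{j-1}$.

Call the intervals $W_i^+$, $i\in A$, windows. Let $\sigma$ be a segment of weight $l$ and cost $\mu$ whose range meets $a\geq2$ windows. We claim that
\begin{equation}\label{seg}
\sum_{i\in A}|g_i(P_{I_i}\sigma)|\le\Lambda'a^\kappa\mu^{1/q},\qquad\text{where }\Lambda'=10n_{j-1}+\Lambda/100.
\end{equation}
Suppose that $l\ge j$. By (ii), the $s_i'$ contribute at most $4\mu^{1/q}$. If $l=j$, the $r_i$ contribute nothing by \eqref{osc}, since $g_i$ vanishes on the colour $h$. If $l>j$, they contribute at most $400n_j\mu^{1/q}/m_{j+1}\le\mu^{1/q}$.

Suppose that $l<j$. Cut $\sigma$ according to its blocks into at most $n_l$ pieces, each of cost at most $\min(1,\mu)$. By \eqref{inner}, the $s_i'$ contribute at most $8n_l\mu^{1/q}$. On the pieces that meet only one window, the $r_i$ contribute at most $n_l\mu^{1/q}$. Let the remaining pieces meet $a_1,\dots,a_k\ge2$ windows. As they are successive, $\sum_b a_b\le2a$. On each piece apply \eqref{osc}, and then apply the definition of $\Lambda$ to the corresponding part of the string. This is possible because $g_i$ vanishes before $W_i^+$. The contribution of the $r_i$ on these pieces is at most
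\[
\frac{\Lambda}{m_l}\sum_{b\le k}a_b^\kappa\min(1,\mu)^{1/q}\le\frac{\Lambda}{m_l}(2a)^\kappa k^{1-\kappa}\min(1,\mu)^{1/q}\le\frac{4\Lambda}{\sqrt{m_l}}\,a^\kappa\mu^{1/q}.
\]
Here we used $k^{1-\kappa}\le k^{1/q}n_l^{2\cdot4^{-j}}\le k^{1/q}\sqrt{m_l}$ and $k\min(1,\mu)\le2\mu$. This proves \eqref{seg}.

Now evaluate $w=\sum_{i\in A}\pm P_{I_i}g_i$ on successive tests of types (V2) and (V3). Those meeting only one window contribute at most $5^q|A|$ to the sum in \eqref{dual}. For the others, the numbers of windows met add up to at most $2|A|$. Since $\kappa q\ge1$, \eqref{seg} gives $\|w\|\le(5+2\Lambda')|A|^\kappa$. Hence $\Lambda\le5+2\Lambda'$, and $\Lambda\le30n_{j-1}$.

By (i), it follows that $\|\sum_{i\in A}g_i\|\le31n_{j-1}n_j^\kappa$. Lemma \ref{chain} gives
\[
\frac{\eps n_j}{2m_jK_j}-1\le62\|T\|n_{j-1}n_j^{\kappa+1/q}=62\|T\|\frac{n_{j-1}n_j}{m_j^2}.
\]
For large $j\in L_h$ this contradicts \eqref{growth}.
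\end{proof}

We write $\bar x$ for the class of $x$ in $X/X_H$.

\begin{proposition}\label{modH}
There is $\lambda\in\R$ such that the operator $x\mapsto\overline{Tx}-\lambda\bar x$ is compact.
\end{proposition}
\begin{proof}
Let $j$ be large and odd, and put $\eta=n_j^{-1/2}$. Call a node $h$ of weight $j$ and age less than $n_j$ {\it good} if $\dist(\overline{T\zeta},\R\bar\zeta)\le\eta$ for all the blocks $\zeta$ of colour $h$ which start sufficiently late.

\smallskip
{\it Step 1: every root of weight $j$ is the root of a good node.} Suppose that this fails for the root $h_1$. Using Proposition \ref{colour}, choose successively blocks $\zeta_1,\dots,\zeta_{n_j}$ such that $\zeta_i$ has colour $h_i$, $h_{i+1}$ is the last node of $\zeta_i$, and
\[
\dist(\overline{T\zeta_i},\R\bar\zeta_i)>\eta,\qquad\dist(T\zeta_i,Y_{h_i})\le n_j^{-2}.
\]
Take $g_i\in B_{X^*}$ vanishing on $X_H$ and on $\zeta_i$, with $g_i(T\zeta_i)>\eta$. Let $s$ be equal to $g_i$ on the nodes of colour $h_i$, for $i\le n_j$, and to $0$ elsewhere.

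We estimate $\|s\|$ by \eqref{dual}. The tests that involve only one of these colours contribute at most $4^qn_j$ in total. No test (V3) involves two of them. A segment involving two of them contains one of the nodes $h_i$, so a successive family has at most $n_j$ such segments. Between the first and the last of these colours, such a segment $\sigma$ runs through whole blocks $\zeta_i$, and $s(\zeta_i)=0$. Hence $|s(\sigma)|\le2\mu(\sigma)^{1/q}$. It follows that $\|s\|\le5n_j^{1/q}$.

Lemma \ref{ext}$(b)$ gives $w\in X^*$ with $\|w\|\le35n_j^{1/q}$ which agrees with $g_i$ on $Y_{h_i}$ for each $i$. Then $w(T\zeta_i)\ge\eta/2$. As $\sum_i\zeta_i$ is a segment, we obtain $n_j\eta/2\le70\|T\|n_j^{2/q}$. This is false for large $j$.

\smallskip
{\it Step 2: strings are almost eigenvectors.} By Step 1 there are three distinct junctions $\g_1,\g_2,\g_3$ made of good nodes. Let $y$ be a full string which starts sufficiently late, and put $\zeta_{a,k}=\zeta(\g_a,y,k)$. We claim that if $0$ is a median of $(\xi_{a,k})_k$ for each $a$, then
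\begin{equation}\label{l1}
\Big\|\sum_{a,k}\xi_{a,k}\bar\zeta_{a,k}\Big\|\ge\frac12\sum_{a,k}|\xi_{a,k}|.
\end{equation}
Indeed, $K_j$ is even, so there are signs $\epsilon_{a,k}$ with $\sum_k\epsilon_{a,k}=0$ and $\epsilon_{a,k}\xi_{a,k}\ge0$. Put $s(\delta_t)=\epsilon_{a,k}c(t)$ for $t\in\zeta_{a,k}$, and $s=0$ elsewhere. A branch meets at most one of these blocks. So $s$ is balanced and is controlled by the probability measure $\nu(\{l+1\})=c_l$. Also $s(\zeta_{a,k})=\epsilon_{a,k}$. The extension of $s$ given by Lemma \ref{ext}$(a)$ proves \eqref{l1}.

In particular $\|\bar\zeta_{a,k}\|\ge1/2$. So $\overline{T\zeta_{a,k}}$ is within $\eta$ of some $\lambda_{a,k}\bar\zeta_{a,k}$ with $|\lambda_{a,k}|\le2\|T\|+2$. Let $\lambda_a$ be a median of $(\lambda_{a,k})_k$. By \eqref{rel}, the vector $u_a=\sum_k(\lambda_{a,k}-\lambda_a)\bar\zeta_{a,k}$ is within $K_j\eta$ of $(\overline{Ty}-\lambda_a\bar y)/m_j$.

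Choose $t_1,t_2,t_3$ with $\sum_a|t_a|=1$ and $\sum_a t_a=\sum_a t_a\lambda_a=0$. Then $\|\sum_a t_au_a\|\le K_j\eta$. By \eqref{l1}, some $a$ satisfies $\sum_k|\lambda_{a,k}-\lambda_a|\le2K_j\eta$, and therefore
\[
\|\overline{Ty}-\lambda_a\bar y\|\le3m_jK_jn_j^{-1/2}.
\]
The right-hand side tends to $0$ as $j\to\infty$.

\smallskip
{\it Step 3: a single scalar.} Fix a free ultrafilter on the integers. The formulas $(z^i)\mapsto(\overline{Tz^i})$ and $(z^i)\mapsto(\bar z^i)$ define two linear maps from the space of weakly null sequences in $Z$ into the ultrapower of $X/X_H$. By Step 2 and Remark \ref{rem}$(b)$, the value of the first map at each point is a scalar multiple of the value of the second. By elementary linear algebra, the first map is $\lambda$ times the second for a single $\lambda$. Since $Z$ is reflexive, the proposition follows.
\end{proof}

\begin{proposition}\label{intoH}
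If $S\in\mathcal L(X,X)$ and $x\mapsto\overline{Sx}$ is compact, then $S$ is compact.
\end{proposition}
\begin{proof}
Fix a large odd $j$ and write $K=K_j$. By an {\it $H$-functional} we mean a compatible functional with finite range which vanishes on all the $\delta_t$.

\smallskip
{\it Step 1: splitting an $H$-functional.} Let $g$ be an $H$-functional with $\|g\|\le1$ and range in a finite interval $W$. Put $a=\min W-1$, and let $\nu$ be $5^q$ times the sum of $\nu_g$ and the unit mass at $a$. Let $R_1<\dots<R_K<\{a\}$. For each $k$, let $\mathcal F_k$ be a finite set of pairs $(f,\nu')$ containing $(0,0)$. Here $\nu'$ is a measure on $R_k$ of mass at most $2\cdot5^qn_j$, and $f$ is a $\nu'$-controlled $H$-functional. We claim that $g=\sum_kg_k$, where the $g_k$ are $H$-functionals with ranges in $W$ and
\[
f+g_k\text{ is }(\nu'+\nu)\text{-controlled for all }(f,\nu')\in\mathcal F_k.
\]

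Suppose that the $g_k$ are defined, with this control, below the level $n\in W$. Write $\alpha_i=A_i(x_n)^{1/q}$ and fix $d\in D_{2n}$. Put
\[
u(i)=g(P_i(x_n+a_nz_d)),\qquad u_k(i)=g_k(P_ix_n)\quad(i<n),\qquad\rho_i=\nu(i,n]^{1/q}\alpha_i .
\]
Let $O_k$ be the set of all $t$ such that $|f(Q_ix_n)+t|\le(\nu'+\nu)(i,n]^{1/q}\alpha_i$ for all $i<a$ and all $(f,\nu')\in\mathcal F_k$. Then \eqref{constr} holds for $l<n$, $\rho_i\ge|u(n)-u(i)|$, and $|u(n)|\le\alpha_a$.

Suppose that $u(n)$ belongs to no $O_k$. For each $k$ choose a violated inequality. It has $i<\max R_k$, and we may assume that $i\ge\min R_k-1$. Set
\[
b=\alpha_a^q,\qquad b_k=\alpha_{\max R_k}^q,\qquad\beta_k=\alpha_i^q-b_k,\qquad\mu_k=5^{-q}\nu'(i,n].
\]
By \eqref{lower}, $|f(Q_ix_n)|\le5(\beta_k\mu_k)^{1/q}$. So $5\Theta_k<b^{1/q}$ for all $k$, contrary to Lemma \ref{slack}.

Lemma \ref{split} therefore gives numbers $t_{k,d}=(u_k(n)-u_k(n-1))/a_n$, all of the same sign and with sum $g(z_d)$. The values $g_k(z_d)=t_{k,d}$ satisfy the required bounds on the tests (V4) of level $n$.

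By Lemma \ref{davie}$(b)$, there is $\psi_k\in H_n^*$ which takes the value $t_{k,d}-g(z_d)/K$ at $z_d$ and at $z_d'$ for $d\in D_{2n}$, and which vanishes on the other members of the two orthonormal systems. By Bessel's inequality we can take $\|\psi_k\|_\infty\le2\|P_{\{n\}}g\|$. On $H_n$ define $g_k=g/K+\psi_k-\E_{k'}\psi_{k'}$. These functionals have the prescribed values, add up to $g$, and have norm at most $5\|P_{\{n\}}g\|$. So the bounds on (V1) hold too. The resulting $g_k$ are compatible, and the claim is proved.

\smallskip
{\it Step 2: conclusion.} Suppose that $S$ is not compact. There are strings $y^i$ with $\min\ran y^i\to\infty$ and $\|Sy^i\|\ge\eps>0$. We may assume that $Sy^i-z^i\to0$ in $X$ for a weakly null sequence $(z^i)$ in $H$. Take the $H$-part of a norming functional of $Sy^i$ and restrict it to an interval which almost supports $z^i$. Restore compatibility on the two adjacent levels by Lemma \ref{davie}$(b)$, and divide by $6$. For large $i$ we obtain $H$-functionals $g^i$ with $\|g^i\|\le1$, $g^i(z^i)\ge\eps/7$ and $\min\ran g^i\to\infty$.

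For every $M$, and beyond any given level, there are $M$ indices $i$, $H$-functionals $g_i$ and finitely supported measures $\nu_i$ of mass at most $2\cdot5^q$, such that
\[
g_i(z^i)\ge\frac{\eps}{7K},\qquad\sum_{i\in A}g_i\ \text{ is controlled by }\sum_{i\in A}\nu_i\ \text{ whenever }|A|\le n_j .
\]
To pass from $M$ to $M+1$, take $K$ families in successive intervals $R_k$. Let $\mathcal F_k$ consist of the sums of fewer than $n_j$ pairs $(g_i,\nu_i)$ of the $k$-th family. Split a very late $g^i$ by Step 1. For some $k$ the $k$-th piece is at least $\eps/(7K)$ at $z^i$, and we append it to the $k$-th family.

Let $\hat g_i\in X^*$ be the extension of $g_i$ given by Lemma \ref{ext}$(a)$. We can arrange that $\varphi_i=S^*\hat g_i$ satisfies $(*)$ and $\varphi_i(y^i)\ge\eps/(8K)$. Take $A$ and $v$ from Lemma \ref{chain}, and let $w\in X^*$ be the extension of $\sum_{i\in A}g_i$. Then $\|w\|\le6n_j^{1/q}$. The functional $w-\sum_{i\in A}\hat g_i$ vanishes on $X_H$ and has norm at most $12n_j$. If the family starts late enough, then $\|\overline{Sv}\|\le1/(12n_j)$. Hence
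\[
\frac{\eps n_j}{8m_jK_j^2}-2\le w(Sv)\le12\|S\|n_j^{2/q},
\]
which is false for large $j$.
\end{proof}

\subsection{Compact perturbations of the identity}
Fix a compact operator $S$ on $X$. Let $Z_{(n)}$ and $X^*_{(n)}$ consist of the elements of $Z$ and $X^*$ supported on the levels $\ge n$. Put
\[
\theta_n=\sup\{g(Sz):\ z\in B_{Z_{(n)}},\ g\in B_{X^*_{(n)}}\}.
\]

We need a linear version of Lemma \ref{ext}$(a)$ for functionals with $\|G\|_1:=\sum_l\|P_{\{l\}}G\|<\infty$. Let $RG$ vanish on $H$ and take the value $G(y_{n-1})/(m_jK_j)$ at each node $(\g,y,k)$ of weight $j$ and level $n$. By \eqref{dual}, $\|RG\|_1\le\|G\|_1/2$. So $L=\sum_{k\ge0}R^k$ satisfies $\|LG\|\le2\|G\|_1$. If $G$ is compatible and balanced, then $LG\in X^*$.

Let $\Delta G$ be the balanced functional obtained from $G$ by subtracting, at each node $(\g,y,k)$, the average of $G(\delta_{(\g,y,k')})$ over $k'$. For $G\in X^*$ we have $\Delta G=G-RG$. Hence
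\begin{equation}\label{LD}
G=L\Delta G\qquad\text{if }G\in X^*\text{ and }\|G\|_1<\infty .
\end{equation}

\begin{lemma}\label{trace}
As $n\to\infty$, $|\E_{d\in D_{2n}}(Le_d)(Sz_d)|\le o(1)\,\theta_n$.
\end{lemma}
\begin{proof}
Put $t_k=\E_{d\in D_k}(Le_d)(Sz_d)=\E_{d\in D_k}(Le_d)(Sz_d')$. Since $S$ is compact, $t_k\to0$. For $k>2n$ and $\omega\in\Omega_k$, let
\[
\varphi_\omega=\E_{d\in D_k}z_d(\omega)e_d-\E_{d\in D_{k-1}}z_d'(\omega)e_d .
\]
Then $t_k-t_{k-1}=\E_\omega(L\varphi_\omega)\big(S(|\Omega_k|1_{\{\omega\}})\big)$. We have $\varphi_\omega(\omega)=0$, so Lemma \ref{davie}$(a)$ gives $\|\varphi_\omega\|_\infty\le3|D_k|^{-1/3}$. The functional $\varphi_\omega$ occupies at most two levels, both at least $n$, and $\||\Omega_k|1_{\{\omega\}}\|_p=|D_k|^{1/20}$. Thus $|t_k-t_{k-1}|\le13\theta_n|D_k|^{1/20-1/3}$. Sum over $k>2n$.
\end{proof}

For $(x,f)\in B_Z\times B_{X^*}$ define
\[
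\Phi_i(x,f)=f(P_ix)+\big(A_i(x)A_i(f)\big)^{1/q},\qquad\Phi(x,f)=\inf_{i\ge0}\Phi_i(x,f).
\]
Each $\Phi_i$ depends only on the levels $\le i$, so $\Phi$ is weakly upper semicontinuous. By \eqref{lower}, $f(x)\le\Phi(x,f)$.

\begin{proposition}\label{step}
Let $(x,f)\in B_Z\times B_{X^*}$, and suppose that $\gamma:=\Phi(x,f)-f(x)>0$. For every $l_0$ there is $(x',f')\in B_Z\times B_{X^*}$, equal to $(x,f)$ on the levels $\le l_0$, such that
\[
\Phi(x',f')\ge\Phi(x,f),\qquad f'(Sx')\ge f(Sx),\qquad f'(x')\ge f(x)+\gamma/50 .
\]
\end{proposition}
\begin{proof}
Put $A=1-\|x\|^q$ and $B=1-\|f\|^q$. By the definition of $\gamma$,
\begin{equation}\label{gap}
\big(A_i(x)A_i(f)\big)^{1/q}\ge f(Q_ix)+\gamma\quad\text{for all }i,\qquad\text{and so}\quad(AB)^{1/q}\ge\gamma .
\end{equation}
In particular $\|x\|<1$. We let $n\to\infty$ along a sequence for which $x_n\to x$, and $o(1)$ refers to this limit. Then $a_n\to A^{1/q}$. Put $\tau=\gamma/(10a_n)$, so that $\tau\le B^{1/q}/9$ for large $n$. Averages $\E_d$ are taken over $D_{2n}$.

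\smallskip
{\it Step 1: new functionals in $B_{X^*}$.} By Lemma \ref{davie}$(b)$ there is a function $e'$ on $\Omega_{2n}$, with $\|e'\|_\infty=o(1)$, such that $e'(z_d')=f(z_d)$ for $d\in D_{2n-1}$ and $e'(z_d)=0$ for $d\in D_{2n}$. Introduce an extra index $0$, with $e_0=0$. For $d\in D_{2n}\cup\{0\}$ we construct $f_d\in B_{X^*}$ such that
\[
P_{n-1}f_d=P_{n-1}f,\qquad f_d=e'+\tau e_d\ \text{ on }H_n,\qquad f_d=0\ \text{ on }H_l\ \ (l>n).
\]
These conditions make $f_d$ compatible. Let $\nu$ be equal to $\nu_f$ below $n$, and put $\nu(\{n+i\})=2^{-i-1}A_{n-1}(f)$ for $i\ge0$. This is a probability measure. For large $n$ it satisfies $\nu(\{l-1\})\le2\nu(\{l\})$ for all $l\ge n$. We shall make $f_d$ $\nu$-controlled.

The bound on the tests (V1) of level $n$ follows from $\tau\le B^{1/q}/9$. For (V4), write $\alpha_i=A_i(x_n)^{1/q}$. For large $n$ and all $i<n$, \eqref{gap} and \eqref{lower} give
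\[
\alpha_iA_i(f)^{1/q}\ge f(Q_ix_n)+\gamma/2,\qquad\alpha_i\,\nu(i,n-1]^{1/q}\ge|f(Q_ix_n)| .
\]
Now $\nu(i,n]$ is the mean of $A_i(f)$ and $\nu(i,n-1]$. By concavity, $\alpha_i\nu(i,n]^{1/q}$ is at least $f(Q_ix_n)+\gamma/4$. It is also at least $|f(Q_ix_n)|$. For $d'\in D_{2n}$, the value $f_d(Q_ix_n+a_nz_{d'})$ is $f(Q_ix_n)$ or $f(Q_ix_n)+\gamma/10$. So the required bound holds. The tests (V1) and (V4) of higher levels need no attention, by Remark \ref{rem}.

It remains to define $f_d$ on the nodes of each level $l\ge n$. Fix $\g$ of weight $j$ and $y$ on $[a,l-1]$ as in $(2)$, and put
\[
u(i)=\frac{f_d(P_{i-1}y)}{m_j},\quad u_k(i)=f_d(P_i\zeta(\g,y,k)),\quad\rho_i=\big(\nu(i,l](c_i+\dots+c_{l-1})\big)^{1/q}.
\]
We check that $|u(l)-u(i)|\le\rho_i/2$. The entries $y_{i+1},\dots,y_{l-1}$ contribute at most $\rho_i/m_1$. If $i+1\ge n$, the entry $y_i$ contributes at most $2\rho_i/m_1$. If $i+1<n$, it contributes at most $\rho_i/4$, because $f\in X^*$ is controlled on the corresponding test (V3) of level $i+1$.

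Let $O_k$ be the interval of those values of $u_k(l)$ which give $\nu$-control on the segments containing $h_k$ and ending at $(\g,y,k)$. If no $O_k$ contained $u(l)$, the argument of Lemma \ref{ext} would give $\Theta_k<|u(l)|\le\frac12\nu(a,l]^{1/q}$ for all $k$, contrary to Lemma \ref{slack}. So Lemma \ref{split} defines $f_d$ on these nodes. The defining relation of $X$ and the bounds on (V2) hold, and
\begin{equation}\label{decay}
\sum_k|f_d(\delta_{(\g,y,k)})|=|f_d(y_{l-1})|/m_j .
\end{equation}
This also gives the bound on (V3). Thus $f_d\in B_{X^*}$. On the nodes of level $n$ the data do not depend on $d$, and we make the same choices for all $d$.

\smallskip
{\it Step 2: averages.} Put $g_d=f_d-f\in X^*_{(n)}$. We claim that
\begin{equation}\label{avg}
\|\E_dz_d\|=o(1),\qquad\|\E_dg_d\|=o(1),\qquad|\E_dg_d(Sz_d)|\le o(1)\,\theta_n .
\end{equation}
The first estimate follows from orthonormality. For $l\ge n$ let
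\[
\omega_l=\sup_{y\in B_{E_l}}\big(\E_d|f_d(y)|^2\big)^{1/2}+\|P_{\{l\}}f_0\| .
\]
Both terms can be computed on the tests with range $\{l\}$. By the Hausdorff--Young inequality, $(\E_d|e_d(y)|^2)^{1/2}\le2|D_{2n}|^{-1/q}$ for $y\in B_{H_n}$. Together with \eqref{decay}, this gives $\omega_n=o(1)$ and $\omega_{l+1}\le\omega_l/2$. Hence $\|\E_dg_d\|$ and $\|g_0\|$ are at most $\|Q_{n-1}f\|+2\omega_n=o(1)$.

Applying \eqref{LD} to $f_d-f_0$, we obtain
\[
g_d=g_0+\tau Le_d+\sum_{l>n}L\Delta P_{\{l\}}(f_d-f_0).
\]
By Lemma \ref{trace}, the first two terms contribute $o(1)\theta_n$ to $\E_dg_d(Sz_d)$.

Fix $l>n$. To a family $\xi=(\xi_t)$ indexed by the triples of level $l$, associate the functional $G_\xi$ supported by these nodes, with $G_\xi(\delta_t)=\xi_tc(t)^{1/q}$. Then $L\Delta G_\xi\in X^*_{(n)}$ has norm at most $4\|\xi\|_\infty$. So there is an operator $U:Z_{(n)}\to\ell_1$ with $\|U\|\le4\theta_n$ and $(L\Delta G_\xi)(Sz)=\sum_t\xi_t(Uz)_t$. We have $P_{\{l\}}(f_d-f_0)=G_{\xi^d}$, where $\E_d|\xi^d_t|^2\le\omega_l^2$ for each $t$. By the Cauchy--Schwarz and Khintchine inequalities,
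\begin{align*}
\Big|\E_d\sum_t\xi_t^d(Uz_d)_t\Big|&\le\omega_l\sum_t\big(\E_d|(Uz_d)_t|^2\big)^{1/2}\\
&\le\sqrt2\,\omega_l\,\E_\pm\Big\|U\Big(|D_{2n}|^{-1/2}\sum_d\pm z_d\Big)\Big\|\le6\omega_l\theta_n .
\end{align*}
Summing over $l$ proves \eqref{avg}.

\smallskip
{\it Step 3: the perturbation.} Let $\theta_n'$ be the largest of three numbers: $\theta_n$, the norm of $z\mapsto f(Sz)$ on $Z_{(n)}$, and the norm of $g\mapsto g(Sx)$ on $X^*_{(n)}$. Fix a small $t\in(0,1)$. There are $z\in Z_{(n)}$ and $g\in X^*_{(n)}$, of norm at most $t$, such that
\[
f(Sz)+g(Sx)+g(Sz)\ge t^2\theta_n'/2 .
\]
Indeed, if $\theta_n'=\theta_n$, make the last term at least this large, and replace $(z,g)$ by $(-z,-g)$ if necessary. In the other two cases take $g=0$ or $z=0$. For $d\in D_{2n}$ put
\[
x'=x+\tfrac12a_nz_d+z,\qquad f'=f+\tfrac12g_d+g .
\]
By \eqref{avg}, $\E_df'(Sx')-f(Sx)\ge(t^2/2-o(1))\theta_n'$. So for large $n$ we can fix $d$ such that $f'(Sx')\ge f(Sx)$.

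The vector $x_n+a_nz_d$ is a test, and $\|f+g_d\|\le1$. By convexity,
\[
\|x'\|^q\le1-A/2+O(t)+o(1),\qquad\|f'\|^q\le1-B/2+O(t)+o(1).
\]
The tails of $x$ and $f$ tend to $0$, and $a_nf_d(z_d)=\gamma/10$. Hence, uniformly in $i\ge n$,
\[
f'(P_ix')=f(x)+\gamma/40+O(t)+o(1).
\]
Finally, by \eqref{gap},
\[
\gamma/40+(AB/4)^{1/q}\ge(1/40+4^{-1/100})\gamma>1.01\gamma .
\]
Take $t$ small, and then $n>l_0$ large. Then $(x',f')\in B_Z\times B_{X^*}$, $f'(x')\ge f(x)+\gamma/50$, and $\Phi_i(x',f')\ge f(x)+\gamma=\Phi(x,f)$ for all $i\ge n$. For $i<n$ we have $\Phi_i(x',f')=\Phi_i(x,f)\ge\Phi(x,f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We saw after Lemma \ref{ext} that $X$ is infinite-dimensional. Let $T\in\mathcal L(X,X)$. By Propositions \ref{modH} and \ref{intoH}, $T=\lambda\Id+S$ with $S$ compact. A compact operator on a reflexive space attains its norm. So we may assume that $\lambda\ne0$ and, after dividing by $\lambda$, that $\lambda=1$.

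The function $\Psi(x,f)=\Phi(x,f)+f(Sx)$ is weakly upper semicontinuous on the weakly compact set $B_Z\times B_{X^*}$. It therefore attains its maximum at some point $(x^1,f^1)$. Since $\Psi(x,f)\ge f(Tx)$, this maximum is at least $\|T\|$.

We define maximizers $(x^k,f^k)$ and increasing levels $l_k$ by induction. Choose $l_k$ with $\|Q_{l_k}x^k\|\le1/k$. If $\Phi(x^k,f^k)=f^k(x^k)$, keep the same pair. Otherwise obtain $(x^{k+1},f^{k+1})$ from Proposition \ref{step}, without changing the levels $\le l_k$. Neither term of $\Psi$ decreases, so by maximality both remain constant. Consequently the gap $\Phi(x^k,f^k)-f^k(x^k)$ is multiplied by at most $49/50$ at each step, and it tends to $0$.

The pairs are bounded and eventually constant on each level. Hence they converge weakly to some $(x,f)\in B_Z\times B_{X^*}$. As $S$ is compact, $f(Sx)=f^1(Sx^1)$. Moreover,
\[
f(x)=\lim_kf(P_{l_k}x)=\lim_kf^k(P_{l_k}x^k)=\lim_kf^k(x^k)=\Phi(x^1,f^1).
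\]
Thus $f(Tx)=\Psi(x^1,f^1)\ge\|T\|$, and $T$ attains its norm at the image of $x$ in $B_X$.
\end{proof}

\section{Consequences}\label{S4}

The theorem of Holub and Mujica \cite{Ho,Mu} concerns reflexive spaces $E$ and $F$, one of which has the compact approximation property. It states that $NA(E,F)=\mathcal L(E,F)$ if and only if every operator from $E$ into $F$ is compact. Since the identity of $X$ is not compact, Theorem \ref{main} gives the following.

\begin{corollary}
The theorem of Holub and Mujica is false without its approximation hypothesis, even for $E=F$.
\end{corollary}

The first assertion below answers \cite[Problem 2]{DJM}.

\begin{corollary}
$(i)$ Every operator on $X^*$ attains its norm. In particular, so does the adjoint of every operator on $X$.

$(ii)$ If $T\in\mathcal L(X,X)$ and $\inf_{\|x\|=1}\|Tx\|>0$, then this infimum is attained.
\end{corollary}
\begin{proof}
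$(i)$ By reflexivity, every operator on $X^*$ has the form $T^*$. If $T$ attains its norm at $x$, then $T^*$ attains its norm at any norming functional of $Tx$.

$(ii)$ We have $T=\lambda\Id+S$ with $S$ compact, and $\lambda\ne0$ because $T$ is bounded below. By the Fredholm alternative $T$ is invertible. Apply Theorem \ref{main} to $T^{-1}$.
\end{proof}

\end{document}
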